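\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[defn]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Pri}{\mathbf{\Delta}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}

\title{Local constancy and ramification of $p$-power torsion Galois representations for varieties with arbitrary reduction}
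\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth proper variety over a $p$-adic field, with any proper flat model. We show that the Galois module $H^i(X_{\Kb},\Z/p^n)$ is determined by the model modulo $\pi^N$ once $N>2h+e\,b(n,i)$. Here $h$ measures the singularities of the model, $e$ is the ramification index and $b(n,i)=n+\log_p i+O(1)$ is explicit. The same quantity bounds the upper ramification breaks of this module, which extends the bound conjectured by Fontaine from good reduction to arbitrary reduction. We give examples in which the bounds are attained.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how precisely one must know the equations of a variety over a $p$-adic field in order to know its $p$-adic Galois representations modulo $p^n$. Schrettner \cite{Schr} showed that a small perturbation of the equations of a curve changes neither its reduction type nor its $\ell$-adic representation for $\ell\ne p$. For $\ell=p$ the full representation is not locally constant, so the question is a quantitative one. We answer it in every dimension and for every type of reduction.

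Let $K/\Q_p$ be a finite extension with uniformiser $\pi$. Normalise the valuation by $v(\pi)=1$ and put $e=v(p)$. For $n,i\ge1$ set
\[b(n,i)=n+\min_{s\in\Z_{\ge0}}\left(s+\frac{i}{p^s(p-1)}\right).\]
Thus $b(n,i)\le n+\frac{i}{p-1}$. We also have $b(n,i)\le n+\lceil\log_p i\rceil+\frac1{p-1}$, with equality when $i$ is a power of $p$. We begin with two concrete statements, in which $p=2$ is allowed.

\begin{thm}\label{intro_hyperelliptic}
Let $f\in\OO_K[x]$ be separable of degree $2g+1$ or $2g+2$, where $g\ge1$, and let $\Delta$ be its discriminant as a binary form of degree $2g+2$. Suppose that $\widetilde f\in\OO_K[x]$ has degree at most $2g+2$ and that $\widetilde f\equiv f \bmod \pi^N$ with
\[N>v(4\Delta)+e\Big(n+\frac1{p-1}\Big).\]
Then the Jacobians of $y^2=f(x)$ and $y^2=\widetilde f(x)$ have isomorphic $p^n$-torsion as Galois modules.
\end{thm}

\begin{thm}\label{intro_hypersurface}
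Let $X\subseteq\mathbb P^{d+1}_K$, $d\ge1$, be a smooth hypersurface given by a primitive form $F$ over $\OO_K$ of degree at least $2$ and discriminant $\Delta$. Let $X'$ be given by a form $\widetilde F\equiv F\bmod\pi^N$ of the same degree. If
\[N>v(\Delta)+e\,b(n,d),\]
then $H^d(X_{\Kb},\Z/p^n)\cong H^d(X'_{\Kb},\Z/p^n)$ as Galois modules.
\end{thm}

Both follow from a general result, in which the discriminant is replaced by an intrinsic invariant of the model, its \emph{defect} $h$ (Definition \ref{defn_defect}). For a local complete intersection $\X$, this is the least $h$ such that elements of valuation at least $h$ kill the torsion of $x^*\Omega^1_{\X/\OO_K}$ for all $x\in\X(\OO_{\Kb})$. It is zero for a smooth model and at most $v(\Delta)/2$ for a hypersurface.

\begin{thm}[see Theorem \ref{main_result}]\label{intro_main}
Let $\X,\X'$ be proper flat $\OO_K$-schemes with smooth connected generic fibres $X,X'$, and let $h$ be the defect of $\X$. Suppose that $\X$ and $\X'$ are isomorphic modulo $\pi^N$, where
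\[N>2h+e\,b(n,i).\]
Then $H^j(X_{\Kb},\Z/p^n)\cong H^j(X'_{\Kb},\Z/p^n)$ as Galois modules for all $j\le i$.
\end{thm}

The two schemes need not lie in a common family or a common ambient space. The bound does not involve the dimension, the Betti numbers or a field of semistable reduction. The theorem also holds for non-proper formal schemes.

Our proof allows the base ring to be perturbed as well as the equations, and this turns local constancy into a ramification bound. Write $G_K^{(u)}=G_K^{u-1}$ for the upper ramification groups in Fontaine's numbering.

\begin{thm}[see Theorem \ref{ramification}]\label{intro_ramification}
Let $\X$ be a proper flat $\OO_K$-scheme of defect $h$, with smooth connected generic fibre $X$. Then $G_K^{(u)}$ acts trivially on $H^i(X_{\Kb},\Z/p^n)$ for all $u>2h+e\,b(n,i)$.
\end{thm}

For smooth $\X$, Fontaine \cite{Fon85} conjectured the bound $e(n+\frac i{p-1})$. This is contained in the case $h=0$. Since bad primes are allowed, we also get global bounds for arbitrary equations.

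\begin{cor}\label{intro_global}
Let $M\ge1$ be an integer.
\begin{enumerate}
\item Let $X/\Q$ be a smooth hypersurface of dimension $d\ge1$ and degree at least $2$, given by a primitive integral form of discriminant $\Delta$. The number field cut out by $H^d(X_{\overline\Q},\Z/M)$ has root discriminant at most $|\Delta|\prod_{p^n\| M}p^{b(n,d)}$.
\item Let $J$ be the Jacobian of $y^2=f(x)$, where $f\in\Z[x]$ and $\Delta$ are as in Theorem \ref{intro_hyperelliptic}. Then $\Q(J[M])$ has root discriminant at most $4|\Delta|M\prod_{p\mid M}p^{1/(p-1)}$, whatever the genus.
\end{enumerate}
\end{cor}

Neither term in the bound can be lowered.

\begin{thm}\label{intro_optimal}
Let $n\ge1$. In each of the following cases there are a field $K$ and models for which Theorem \ref{intro_main} fails with $N=2h+e\,b(n,i)$:
\begin{enumerate}
\item $i=1$, and $h/e$ is any prescribed positive rational number;
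\item $h=0$, and $i$ is any prescribed power of $p$.
\end{enumerate}
The bound of Theorem \ref{intro_ramification} is attained over every $K$ by the Tate curve with parameter $\pi$.
\end{thm}

The proof of Theorem \ref{intro_main} rests on the following observation. Group the points of $X$ according to their reduction modulo $\pi^a$, for some $a$ slightly larger than $h$. Each class is a closed polydisc. The same classes occur for $X'$, and the two polydiscs attached to a class are canonically isomorphic modulo $\pi^{N-a-h}$. The classes form a v-sheaf. Relative to this base, $X$ and $X'$ both have good reduction and are congruent to each other, so we can apply prismatic cohomology fibre by fibre. No resolution of singularities or alteration is needed.

Local constancy within a fixed family, with no explicit radius, was studied by Kisin \cite{Kis99}. Berkovich \cite{Ber94} proved that automorphisms of a formal scheme sufficiently close to the identity act trivially on prime-to-$p$ vanishing cycles. Schrettner \cite{Schr} compares close models of curves by formal automorphisms and blowups, and obtains the $\ell$-adic representation by counting points on regular models. The Newton iteration underlying our Section \ref{section_dilatations} is of the kind used by Elkik \cite{Elk73}. The relation between tubular neighbourhoods and ramification goes back to Abbes and Saito \cite{AS02}.

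The closest earlier result for $\ell=p$ is due to Hahn, Levy and Senger \cite{HLS}. They treat $F$-smooth formal schemes, and recover the Galois representation from a finite reduction when the model is smooth over $\OO_K$. For instance, for a smooth model of dimension $d$ over $\Z_p$ they recover the mod $p^n$ cohomology complex from the reduction modulo $p^{nc}$, where $c=\max(n+1,\lceil\log_p\frac{d+1}{p-1}\rceil+2)$. The idea of making a power of $p$ vanish on the prismatization, which we use in Lemma \ref{crystallinity}, comes from their paper and from Bhatt and Lurie \cite[Example 5.15]{BLb}.

Fontaine's conjecture was proved for $e=1$ and $i<p-1$ by Fontaine \cite{Fon93} when $n=1$, and by Abrashkin \cite{Abr90,Abr15} for all $n$. Hattori \cite{Hat09} and Caruso and Liu \cite{CL11} gave bounds for torsion semistable representations. \v{C}oupek \cite{Cou21,Cou24} used prismatic cohomology to give bounds in all degrees for $n=1$ and good reduction.

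The main contribution of this paper is that no condition on the reduction is needed. Unlike \cite{HLS}, we do not address cup products, or schemes over $\OO_K/\pi^N$ that do not lift. Nor do we claim that the bound is attained for every triple $(h,n,i)$.

\subsection{Layout}
Section \ref{section_closeness} defines the defect and the two notions of closeness that we need. Section \ref{section_dilatations} constructs and compares the polydiscs described above, and Section \ref{section_polydiscs} studies their cohomology. These are combined in Section \ref{section_results} to prove local constancy. Section \ref{section_ramification} treats ramification and Section \ref{section_optimality} treats optimality.

\subsection{Notation and conventions}
We keep $K,\pi,v,e$ as above. We write $G_K$ for the absolute Galois group and $C$ for the completion of $\Kb$. Models are denoted by curly letters and their generic fibres by plain ones. Cohomology is \'etale cohomology, or v-cohomology in the case of v-sheaves. The two agree for the adic spaces and finite constant coefficients that occur here \cite[\S\S14--15]{Sch17}, and we follow the set-theoretic conventions of that paper. Limits, fibres and functors with values in complexes are taken in the derived $\infty$-category.

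\section{Close models}\label{section_closeness}

\begin{defn}
A \emph{model} is a non-empty flat separated formal $\OO_K$-scheme $\X$, topologically of finite type, whose rigid generic fibre $X$ is smooth of pure dimension $d$. A \emph{proper model} is one obtained by completing a proper flat $\OO_K$-scheme. Two models are \emph{$N$-close} if we are given an isomorphism between their reductions modulo $\pi^N$.
\end{defn}

For a proper model, the cohomology of $X_C$ with finite coefficients is that of the algebraic variety $X_{\Kb}$ \cite[Theorem 3.7.2]{Hub96}. Models that are $N$-close in the sense of \cite{Schr} are $N$-close in our sense.

\subsection{The defect}
\begin{defn}\label{defn_defect}
Let $U=\Spf\OO_K\langle X_1,\dots,X_m\rangle/\mathfrak i$ be an affine open of a model $\X$, and let $x\in U(\OO_{\Kb})$. The \emph{defect} of $x$ is the least $h\ge0$ such that elements of valuation $h$ kill the torsion in the kernel and the cokernel of the differential
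\[x^*(\mathfrak i/\mathfrak i^2)\longrightarrow\OO_{\Kb}^{\,m}.\]
The defect $h(\X)$ of $\X$ is the supremum of the defects of its $\OO_{\Kb}$-points.
\end{defn}

The displayed complex is the pullback of the naive cotangent complex, so its homology does not depend on $U$ or on the embedding.

We will use a description by matrices. Let $f$ be a column vector of $r$ generators of $\mathfrak i$, let $J$ be its $r\times m$ Jacobian matrix, and let $\Sigma$ be a matrix whose rows generate the relations among the entries of $f$. Put $c=m-d$. Differentiating $\Sigma f=0$ gives $\Sigma(x)J(x)=0$. Since $X$ is smooth, $J(x)$ has rank $c$ and $\Sigma(x)$ has rank $r-c$. The defect of $x$ is then the largest valuation of a non-zero elementary divisor of $J(x)$ or $\Sigma(x)$.

More generally, let $V$ be a $p$-adically complete valuation ring over $\OO_K$ whose fraction field is algebraically closed of characteristic zero. For rational $h$, we say that $x\in U(V)$ has \emph{defect at most $h$} if the non-zero elementary divisors of $J(x)$ and $\Sigma(x)$ divide $\pi^h$.

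\begin{lemma}\label{defect_all_points}
The number $h(\X)$ is finite. If $h\ge h(\X)$ is rational, then every $V$-point of $\X$ has defect at most $h$.
\end{lemma}
\begin{proof}
For a matrix of rank $c$ over a valuation ring, the last non-zero elementary divisor is the ratio of the ideals generated by the minors of sizes $c$ and $c-1$. The minors of $J$ of size $c$ have no common zero on the generic fibre of $U$, so they generate an ideal containing a power of $\pi$. The same holds for the minors of $\Sigma$ of size $r-c$. This proves finiteness.

It also shows that each of the conditions ``defect at most $h$'' and ``defect at least $h$'' defines a finite union of rational subsets of the adic generic fibre. A quasi-compact open subset containing all classical points is the whole space \cite[\S4]{Hub93}, which proves the second claim.
\end{proof}

By the discriminant of a form we mean the value of the primitive integral polynomial in its coefficients that detects singularity.

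\begin{prop}\label{defect_discriminant}
The hypersurface in Theorem \ref{intro_hypersurface} satisfies $2h(\X)\le v(\Delta)$. The Weierstrass model of the curve in Theorem \ref{intro_hyperelliptic} satisfies $2h(\X)\le v(4\Delta)$.
\end{prop}
\begin{proof}
For a general form $F$ of degree $D\ge2$ in $X_0,\dots,X_m$, let $a_k$ be the coefficient of $X_0^{D-1}X_k$. We claim that
\begin{equation}\label{disc_ideal}
\Delta\in(a_0)+(a_1,\dots,a_m)^2.
\end{equation}
This is a monomial ideal, so we may check the claim over $\Q$. The discriminant vanishes on the linear space $\Pi$ given by $a_0=\dots=a_m=0$. It is invariant under $X_k\mapsto X_k+\epsilon X_0$ for $k\ge1$. Hence its differential at $F\in\Pi$ kills $\Pi$ and the forms $X_0\,\partial F/\partial X_k$. If the Hessian of $F(1,X_1,\dots,X_m)$ at the origin is invertible, these span the hyperplane $a_0=0$. Such $F$ are dense in $\Pi$, and \eqref{disc_ideal} follows.

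Move a given $\OO_{\Kb}$-point of the hypersurface to $(1:0:\dots:0)$. Then $a_0=0$ and the defect of the point is $\min_k v(a_k)$, which gives the first inequality.

The Weierstrass model is glued from two charts of the same shape. A point $(x,y)$ of the chart $y^2=f(x)$ has defect $h=\min(v(2y),v(f'(x)))$. Thus $4f(x)$ and $f'(x)^2$ have valuation at least $2h$, and we apply \eqref{disc_ideal} with $a_0=f(x)$ and $a_1=f'(x)$.
\end{proof}

\subsection{Close untilts}
A \emph{test space} is a product of points, that is, an affinoid perfectoid space
\[S=\Spa(R^\flat[1/t],R^\flat),\qquad R^\flat=\prod_jV_j^\flat.\]
Here each $V_j^\flat$ is an open bounded valuation subring of a complete algebraically closed non-archimedean field of characteristic $p$, and $t$ is a tuple of pseudo-uniformisers. Every affinoid perfectoid space has a v-cover by a test space, obtained by taking the product over all its points. Hence test spaces form a basis of the v-site.

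Put $A=W(R^\flat)$. A map $S\to\Spd K$ is an untilt $R=A/I$ together with an $\OO_K$-algebra structure, where $R=\prod_jV_j$ is a product of valuation rings as in Lemma \ref{defect_all_points}. We choose $t$ so that $[t]$ generates $\pi R$. For rational $a\ge0$, the ideal $[t^a]A$ does not depend on this choice or on the choice of root.

\begin{defn}\label{close_untilts}
Let $Z$ be a small v-sheaf and $N>0$ a rational number. Two maps $z,z':Z\to\Spd K$ are \emph{$N$-close} if, for every test space $S\to Z$, the two untilts $R=A/I$ and $R'=A/I'$ satisfy the following conditions:
\begin{itemize}
\item $[t]$ generates both $\pi R$ and $\pi R'$;
\item $I+[t^N]A=I'+[t^N]A$, and the resulting isomorphism $R/[t^N]\cong R'/[t^N]$ is $\OO_K$-linear.
\end{itemize}
\end{defn}

Theorem \ref{intro_main} only uses the case $z=z'$, so that $R=R'$. The general case is needed in Section \ref{section_ramification}.

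\section{Dilatations of close models}\label{section_dilatations}

Fix rational numbers $h\ge0$, $a>h$ and $w>0$, and put $N=a+h+w$. Let $\X,\X'$ be $\lceil N\rceil$-close models, and let $S$ be a test space with $N$-close untilts $R,R'$. We regard
\[\alpha=[t^a],\qquad\gamma=[t^h],\qquad\lambda=[t^w]\]
as elements of both $R$ and $R'$. The base changes $\X_R$ and $\X'_{R'}$ are identified modulo $\alpha\gamma\lambda$. Each affine open $U\subseteq\X$ corresponds to an affine open $U'\subseteq\X'$, and $U(R/\alpha)=U'(R'/\alpha)$.

\begin{prop}\label{dilatation}
Let $x\in U(R/\alpha)$. Suppose that $x$ lifts to a point $\widetilde x\in U(R)$ which has defect at most $h$ on every factor $V_j$.
\begin{enumerate}
\item The functor sending a $p$-complete $p$-torsion-free $R$-algebra $D$ to the set of points of $\X(D)$ that reduce to $x$ modulo $\alpha$ is represented by an algebra $B_x\cong R\langle T_1,\dots,T_d\rangle$.
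\item The analogous functor for $\X'$ is represented by an algebra $B'_x\cong R'\langle T_1,\dots,T_d\rangle$. In particular $x$ lifts to $U'(R')$.
\item There is a canonical isomorphism $B_x/\lambda\cong B'_x/\lambda$. It is independent of $U$ and $\widetilde x$ and compatible with base change in $S$. If the two untilts coincide and the congruence of models comes from an isomorphism $\X\cong\X'$, it is the reduction of the induced isomorphism $B_x\cong B'_x$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Choose $f,J,\Sigma$ for $U$ as in Section \ref{section_closeness}. The Smith normal form over each $V_j$ gives $P\in\mathrm{GL}_m(R)$ and $Q\in\mathrm{GL}_r(R)$ such that the only non-zero entries of $QJ(\widetilde x)P$ are diagonal entries $\kappa_1,\dots,\kappa_c$ dividing $\gamma$. Since $\Sigma(\widetilde x)J(\widetilde x)=0$, the first $c$ columns of $\Sigma(\widetilde x)Q^{-1}$ vanish. The other $r-c$ columns form a matrix of full rank whose elementary divisors divide $\gamma$. So there is a matrix $L$ over $R$ with
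\begin{equation}\label{relations}
L\,\Sigma(\widetilde x)\,Q^{-1}=\big(\,0\mid\gamma\cdot1_{r-c}\,\big).
\end{equation}

Let $Y=(Y_1,\dots,Y_m)$ and put $F(Y)=Qf(\widetilde x+\alpha PY)$. By Taylor expansion,
\[F_k=\alpha\kappa_kg_k\quad\text{with}\quad g_k\equiv Y_k\bmod\alpha/\gamma\qquad(1\le k\le c).\]
As $\alpha/\gamma$ is topologically nilpotent, $g_1,\dots,g_c,Y_{c+1},\dots,Y_m$ is a coordinate system on $R\langle Y\rangle$. Hence
\[B_x=R\langle Y\rangle/(g_1,\dots,g_c)\]
is a restricted power series ring in $d$ variables.

The matrix $L\,\Sigma(\widetilde x+\alpha PY)\,Q^{-1}$ kills $F$ and is congruent to \eqref{relations} modulo $\alpha$. After division by $\gamma$ its right-hand block is invertible. Therefore $F_{c+1},\dots,F_r$ lie in the ideal $(F_1,\dots,F_c)$. The lifts of $x$ to $D$ factor through $U$, and are the points $\widetilde x+\alpha PY$ with $Y\in D^m$ and $F(Y)=0$. This equation is equivalent to $g_1(Y)=\dots=g_c(Y)=0$, so $B_x$ represents the functor.

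(2) Since both models are flat, the reductions of $f$ and $\Sigma$ modulo $\pi^{\lceil N\rceil}$ lift to equations $f'$ and relations $\Sigma'$ for $U'$. Choose $\widetilde x',P',Q',L',\kappa'_k$ over $R'$ congruent to $\widetilde x,P,Q,L,\kappa_k$ modulo $\alpha\gamma\lambda$. We do not require $\widetilde x'$ to lie on $U'$. Then $P'$ and $Q'$ are invertible. Moreover $\kappa'_k$ divides $\gamma$, because it divides an element congruent to $\gamma$ modulo $\alpha\gamma\lambda$.

The vector $F'(Y)=Q'f'(\widetilde x'+\alpha P'Y)$ is congruent to $F$ modulo $\alpha\gamma\lambda$. Since $\alpha\kappa'_k$ divides $\alpha\gamma$, we get
\[F'_k=\alpha\kappa'_kg'_k\quad\text{with}\quad g'_k\equiv g_k\bmod\lambda\qquad(1\le k\le c).\]
So $g'_k\equiv Y_k$ modulo the topologically nilpotent ideal $(\alpha/\gamma,\lambda)$. The matrix $L'\Sigma'(\widetilde x'+\alpha P'Y)Q'^{-1}$ kills $F'$ and is again congruent to $(0\mid\gamma\cdot1_{r-c})$ modulo $\alpha$. The argument of (1) now applies to $B'_x=R'\langle Y\rangle/(g'_1,\dots,g'_c)$.

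(3) The map $Y\mapsto Y$ gives an isomorphism $\iota:B_x/\lambda\to B'_x/\lambda$. Let $\psi$ and $\psi'$ be functions on $U_R$ and $U'_{R'}$ that agree modulo $\alpha\gamma\lambda$ and vanish at $x$. Represent them by power series that agree modulo $\alpha\gamma\lambda$, and substitute $\widetilde x+\alpha PY$ and $\widetilde x'+\alpha P'Y$. This shows that their images in $B_x$ and $B'_x$ are divisible by $\alpha$, and that
\[\iota(\psi/\alpha)=\psi'/\alpha.\]
The elements $\psi/\alpha$ include the $Y_k$, so this property characterises $\iota$. It refers to no choice other than $U$, and the property for a smaller affine open implies the property for $U$. The remaining assertions follow from the same characterisation.
\end{proof}

As a first application, the defect is itself locally constant.

\begin{cor}\label{defect_constant}
Let $\X,\X'$ be $N$-close models with $N>2h(\X)$. If $X'$ is connected, then $h(\X')\le h(\X)$.
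\end{cor}
\begin{proof}
Choose rational numbers $h(\X)<h_0<h_1<a<N-h_1$, and apply Proposition \ref{dilatation} with $h=h_1$ and $R=R'=\OO_C$. A point of either model with defect at most $h_1$ is congruent modulo $\pi^a$ to a point of the other. The matrices $J,\Sigma$ at these two points are congruent modulo $\pi^a$ and have the same ranks. As $a>h_1$, they have the same elementary divisors.

Thus $\X'$ has an $\OO_C$-point of defect at most $h(\X)$, and none with defect in $(h(\X),h_1]$. By the proof of Lemma \ref{defect_all_points}, the loci of defect at most $h_0$ and at least $h_1$ are disjoint open sets covering $X'$. The first is non-empty, so the second is empty.
\end{proof}

\section{Cohomology of polydiscs}\label{section_polydiscs}

A closed polydisc has very large cohomology with $\Z/p^n$-coefficients. In this section we show that in degrees up to $i$, this cohomology is naturally a retract of a complex that depends only on a finite reduction. Naturality matters because the polydiscs $B_x$ have no preferred coordinates.

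Fix $n,i\ge1$, an integer $s$ attaining the minimum in $b(n,i)$, and a rational number $\rho>0$. Put
\[w=e\,b(n,i)+2\rho,\qquad\lambda=[t^w],\]
and fix a rational number $N>w$.

\begin{defn}
A \emph{polydisc} consists of a test space $S$ with two $N$-close untilts $R=A/I$ and $R'=A/I'$, possibly equal, and an $R'$-algebra $B$ isomorphic to $R'\langle T_1,\dots,T_d\rangle$. Its generic fibre is $B_\eta=\Spa(B[1/p],B)$. Its \emph{reduction} consists of $S$, the first untilt $R$, and the $R/\lambda$-algebra $B/\lambda$. Morphisms of polydiscs, and of reductions, are maps of test spaces together with compatible maps of algebras.
\end{defn}

\begin{thm}\label{retract}
There is a functor $\mathcal F$ from reductions to complexes of abelian groups, together with maps
\[\tau^{\le i}\RG(B_\eta,\Z/p^n)\longrightarrow\mathcal F(B/\lambda)\longrightarrow\RG(B_\eta,\Z/p^n)\]
which are natural in the polydisc $B$ and whose composite is the canonical map.
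\end{thm}

\subsection{Prismatic cohomology}
Let $\Pri$ be the prismatic cohomology of $B$ relative to the perfect prism $(A,I')$, with its semilinear Frobenius $\varphi$. Put $A_n=A/p^n$ and $\Pri_n=\Pri\otimes^L_AA_n$. We use three standard facts, all natural in $(A,I',B)$.
\begin{enumerate}
\item[(P1)] There is an isomorphism $\RG(B_\eta,\Z/p^n)\cong\fib(\varphi-1:\Pri_n[1/I']\to\Pri_n[1/I'])$ \cite[Theorem 9.1]{BS22}.

\item[(P2)] Since $A$ is perfect, we may view the Nygaard filtration $\Fil^k$ as a filtration of $\Pri$ itself. It is complete, and $\varphi$ lifts to a filtered map $\varphi_k:\Fil^k\to I'^k\Pri$. This map identifies the $k$-th graded piece with $\tau^{\le k}(I'^k\Pri/I'^{k+1}\Pri)$. The $j$-th cohomology group of $\Pri/I'\Pri$ is a twist of $\Omega^j_{B/R'}$. See \cite[Theorems 6.3 and 15.3]{BS22} and \cite[\S\S5.1--5.2]{BLa}.

\item[(P3)] Let $\overline A$ be the quotient of $A$ by a regular sequence generating an open ideal. For an $\overline A$-algebra $E$, let $A\to W(E)$ be the $\delta$-map lifting $A\to E$, and put
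\[\mathcal W_B(E)=\Map_{R'}\big(B,\;W(E)\otimes^L_AR'\big).\]
Then $\Pri\otimes_A^L\overline A\cong\RG(\mathcal W_B,\OO)$, and $\varphi$ is induced by the Witt vector Frobenius when the ideal is $\varphi$-stable \cite[\S\S5--6]{BLb}.
\end{enumerate}
For polydiscs, (P3) can be seen directly. Every prism over $B$ maps to the prismatization compatibly with Frobenius, which gives a natural comparison map. In coordinates, $\mathcal W_B$ is the quotient of $W^d$ by $W^d$ acting through a generator of $I'$. The functions on the nerve of this action are free $\delta$-rings, and they form the \v{C}ech--Alexander complex of $B$.

\subsection{Dependence on the reduction}
Choose $\epsilon\in R^\flat$ such that $[\epsilon]$ maps to a primitive $p$-th root of unity in every factor of $R$. Put
\[\mu=[\epsilon]-1,\qquad\xi=\varphi(\mu)/\mu,\qquad y=[t^\rho],\qquad\omega=\varphi^{-s}(\mu)^iy^2,\qquad\widetilde\lambda=p^{n+s}\omega.\]
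Then $\xi$ generates $I$. The ideals generated by these elements do not depend on the choices of $\epsilon$ and $t$. Our constructions use only these ideals, and are therefore natural in $S$.

The image of $\varphi^{-s}(\mu)$ in $R$ has valuation $e/(p^s(p-1))$, so $\widetilde\lambda R=\lambda R$. Since $N>w$, we also have $\widetilde\lambda R'=\lambda R'$. Hence $I+\widetilde\lambda A=I'+\widetilde\lambda A$. As $p^n$ divides $\widetilde\lambda$, this gives
\begin{equation}\label{same_ideal}
I'A_n=\xi A_n.
\end{equation}
Modulo $p$, the elements $\mu,\xi,y$ are pseudo-uniformisers. So they are non-zero-divisors in $A_n$, and inverting any one of them gives the same ring $A_n[1/y]$. Let
\[\mathfrak a=\big(p^n,\;\varphi(\mu)^iy^{p+1}\big),\qquad\overline A=A/\mathfrak a.\]
The ideal $\mathfrak a$ is open, $\varphi$-stable and generated by a regular sequence.

\begin{lemma}\label{crystallinity}
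The complex $\Pri\otimes^L_A\overline A$ of $\overline A$-modules, with its Frobenius, is a functor of the reduction $B/\lambda$.
\end{lemma}
\begin{proof}
Let $\mathfrak b\subseteq A$ be the ideal generated by $p^{n+s-k}\varphi^k(\omega)$ for $0\le k\le n+s$. For $k\le s$ this generator is divisible by $p^n$, and for $k\ge s+1$ it is divisible by $\varphi(\mu)^iy^{p+1}$. Thus $\widetilde\lambda\in\mathfrak b\subseteq\mathfrak a$.

We claim that $\mathfrak b$ is stable under $\delta$. For $j\ge1$ and $x\in A$ we have
\[\delta(p^jx)=p^{j-1}\varphi(x)-p^{jp-1}x^p\in\big(p^{j-1}\varphi(x),\,p^jx\big),\]
which deals with all generators but the last. The set of $x$ with $\delta(x)\in xA$ is closed under products, and contains $[u]$ and $[u]-1$ for all $u\in R^\flat$. So it contains the last generator $\varphi^{n+s}(\omega)$, and the claim follows.

For an $\overline A$-algebra $E$, the $\delta$-map $A\to W(E)$ therefore factors through the $\delta$-ring $A/\mathfrak b$, and so kills $\widetilde\lambda$. Since $\widetilde\lambda$ is a non-zero-divisor in $A$, $R'$ and $B$, we obtain
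\[W(E)\otimes^L_AR'=W(E)\otimes^L_{A/\widetilde\lambda}R/\lambda,\qquad
\mathcal W_B(E)=\Map_{R/\lambda}\big(B/\lambda,\;W(E)\otimes^L_{A/\widetilde\lambda}R/\lambda\big).\]
The last expression, and the map on it induced by the Witt vector Frobenius, involve only the reduction. Now apply (P3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{retract}]
For a unit $x$ of $A_n[1/y]$ and a complex $M$ of $A_n$-modules, write $xM=M\otimes_{A_n}xA_n$. By (P1) and \eqref{same_ideal}, the complex $\mathcal T=\RG(B_\eta,\Z/p^n)$ is the fibre of $\varphi-1$ on $\Pri_n[1/y]$. Define
\[\mathcal F=\fib\big(\varphi-1:\ \mu^{-i}y^{-1}\Pri_n\longrightarrow\varphi(\mu)^{-i}y^{-p}\Pri_n\big).\]
There is an evident map $\mathcal F\to\mathcal T$.

We first check that $\mathcal F$ depends only on the reduction. The complex $y\Pri_n$ is complete for the filtration by $y^k\Pri_n$, $k\ge1$, and $\varphi$ is zero on the graded pieces. So $\varphi-1$ is invertible on $y\Pri_n$, and we may divide the source and the target by this complex. Hence
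\[\mathcal F=\fib\big(\varphi-1:\ \Pri\otimes^L_AE_1\to\Pri\otimes^L_AE_2\big),\qquad
E_1=\frac{\mu^{-i}y^{-1}A_n}{yA_n},\quad E_2=\frac{\varphi(\mu)^{-i}y^{-p}A_n}{yA_n}.\]
Both $E_1$ and $E_2$ are $\overline A$-modules. By Lemma \ref{crystallinity}, $\mathcal F$ is a functor of $B/\lambda$.

To construct the first map we adapt the argument of \cite[Theorem 10.1]{BMS19}. Let $\mathcal N=\Fil^i\otimes^L_AA_n$, with its maps $\can:\mathcal N\to\Pri_n$ and $\varphi_i:\mathcal N\to\xi^i\Pri_n$. By (P2), $\can$ becomes an isomorphism after inverting $y$. Also by (P2), the cone $\mathcal K$ of $\varphi_i$ is a finite extension of twists of $(\Omega^j_{B/R'}/p^n)[-j]$ with $j>i$. Here we use that the $\Omega^j_{B/R'}$ are $p$-torsion-free. So $\mathcal K$ lies in degrees at least $i+1$.

Since $\varphi(\mu)=\xi\mu$, we can define for $k\ge0$
\[\mathcal G_k=\fib\big(\varphi_i-\can:\ \mu^{-i}y^{-p^k}\mathcal N\longrightarrow\mu^{-i}y^{-p^{k+1}}\Pri_n\big).\]
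These complexes form a direct system with colimit $\mathcal T$. The cone of $\mathcal G_k\to\mathcal G_{k+1}$ is the fibre of
\[\varphi_i-\can:\ \mathcal N\otimes^L_{A_n}\frac{\mu^{-i}y^{-p^{k+1}}A_n}{\mu^{-i}y^{-p^k}A_n}\longrightarrow\Pri_n\otimes^L_{A_n}\frac{\mu^{-i}y^{-p^{k+2}}A_n}{\mu^{-i}y^{-p^{k+1}}A_n}.\]
Here $\can$ is zero, because the map between the coefficient modules is zero. As $\varphi$ is bijective on $A_n$, the cone of $\varphi_i$ is isomorphic to the derived reduction of $\mathcal K$ modulo a power of $y$. This lies in degrees at least $i$, so the fibre lies in degrees at least $i+1$.

It follows that $\tau^{\le i}\mathcal G_0\to\tau^{\le i}\mathcal T$ is an isomorphism. The map $\mathcal G_0\to\mathcal T$ factors through $\mathcal F$, by means of $\can$ on the source and the inclusion $\mu^{-i}A_n\subseteq\varphi(\mu)^{-i}A_n$ on the target. The composite $\tau^{\le i}\mathcal T\cong\tau^{\le i}\mathcal G_0\to\mathcal F$ is the required map.
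\end{proof}

\section{Galois representations of close models}\label{section_results}

We now glue the comparisons on polydiscs. Given $z,z':Z\to\Spd K$, write $X_Z$ for the pullback of the diamond of $X$ along $z$, and $X'_Z$ for the pullback of the diamond of $X'$ along $z'$. We include the much easier case $\ell\ne p$, which is needed for Corollary \ref{intro_global}.

\begin{thm}\label{comparison}
Let $N>0$ be rational, let $\X,\X'$ be $\lceil N\rceil$-close models of defect at most $h$, and let $z,z':Z\to\Spd K$ be $N$-close. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\Lambda=\Z/p^n$ and $N>2h+e\,b(n,i)$;
\item[(b)] $\Lambda=\Z/\ell^n$ for a prime $\ell\ne p$, and $N>2h$.
\end{enumerate}
Then for $j\le i$ there are homomorphisms
\[\Phi_Z:H^j(X_Z,\Lambda)\longrightarrow H^j(X'_Z,\Lambda),\]
compatible with pullback in $Z$. If $z=z'$, then $\Phi_Z$ is bijective. If in addition the congruence of models comes from an isomorphism $\X\cong\X'$, then $\Phi_Z$ is induced by that isomorphism.
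\end{thm}
\begin{proof}
Increase $h$ slightly so that it is rational. Write $N=a+h+w$ with rational $a>h$ and $w>0$. In case (a) we take $w=e\,b(n,i)+2\rho$ with $\rho>0$. These choices are made independently of $Z$.

For a test space $S\to Z$, let $X^0(S)$ be the set of points of $\X(R)$ that factor through an affine open. The sheafification of $X^0$ is $X_Z$. Define $X'^0$ in the same way using $\X'(R')$. By Lemma \ref{defect_all_points} and Proposition \ref{dilatation}(2), applied in both directions, $X^0(S)$ and $X'^0(S)$ have the same image
\[\mathcal Q(S)\subseteq\X(R/\alpha)=\X'(R'/\alpha).\]

Let $\mathcal C$ be the category of pairs $(S,x)$ with $S$ a test space over $Z$ and $x\in\mathcal Q(S)$. The presheaf $\mathcal Q$ is the homotopy colimit over $\mathcal C$ of the representable presheaves $S$. By Proposition \ref{dilatation}(1), the fibre product $X^0\times_{\mathcal Q}S$ is the functor of points of $(B_x)_\eta$. Homotopy colimits of presheaves commute with pullback and with sheafification. So $X_Z$ is the homotopy colimit of the $(B_x)_\eta$, and likewise for $X'_Z$. Therefore
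\begin{equation}\label{descent}
\RG(X_Z,\Lambda)=\lim_{(S,x)}\RG((B_x)_\eta,\Lambda),\qquad
\RG(X'_Z,\Lambda)=\lim_{(S,x)}\RG((B'_x)_\eta,\Lambda).
\end{equation}

In case (b), closed polydiscs over geometric points are acyclic \cite[Example 0.4.6]{Hub96}. So pullback identifies the terms of both limits with $\RG(S,\Lambda)$. This gives an isomorphism $\Phi_Z$ with all the stated properties.

In case (a), $B_x$ is a polydisc for the pair of untilts $(R,R)$, and $B'_x$ is one for the pair $(R,R')$. Proposition \ref{dilatation}(3) identifies their reductions naturally in $(S,x)$. Theorem \ref{retract} gives a natural map
\[\tau^{\le i}\RG((B_x)_\eta,\Lambda)\longrightarrow\mathcal F(B_x/\lambda)\cong\mathcal F(B'_x/\lambda)\longrightarrow\RG((B'_x)_\eta,\Lambda).\]
It factors uniquely through a natural map
\[\Phi_x:\tau^{\le i}\RG((B_x)_\eta,\Lambda)\longrightarrow\tau^{\le i}\RG((B'_x)_\eta,\Lambda).\]
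Truncating the terms of \eqref{descent} does not change the cohomology of the limits in degrees at most $i$. We define $\Phi_Z$ as the map induced by the limit of the $\Phi_x$. Pullback in $Z$ corresponds to restricting the index category, so it commutes with $\Phi_Z$.

Suppose that $z=z'$, and fix $(S,x)$. By lifting the images of a set of coordinates, we lift $B_x/\lambda\cong B'_x/\lambda$ to a map of $R$-algebras $B_x\to B'_x$. This map is an isomorphism, since it is one modulo $\lambda$. By the naturality in Theorem \ref{retract}, it induces $\Phi_x$. Hence every $\Phi_x$ is an isomorphism, and so is $\Phi_Z$. If the congruence comes from an isomorphism $\X\cong\X'$, then that isomorphism provides lifts which are natural in $(S,x)$. This proves the last assertion.
\end{proof}

\begin{thm}\label{main_result}
Let $\X,\X'$ be $N$-close models, and let $h\ge h(\X)$. Assume that $X'$ is connected or that $h(\X')\le h$. If $N>2h+e\,b(n,i)$, then there are $G_K$-equivariant isomorphisms
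\[H^j(X_C,\Z/p^n)\cong H^j(X'_C,\Z/p^n)\qquad(j\le i).\]
There are also compatible isomorphisms $H^j(X_L,\Z/p^n)\cong H^j(X'_L,\Z/p^n)$ for $j\le i$ and all finite extensions $L/K$.
\end{thm}
\begin{proof}
By Corollary \ref{defect_constant} we have $h(\X')\le h$ in either case. Apply Theorem \ref{comparison} with $z=z'$, taking $Z=\Spd C$ and $Z=\Spd L$. The group $G_K$ acts on $\Spd C$ over $\Spd K$, so equivariance is a case of compatibility with pullback.
\end{proof}

For proper models this is Theorem \ref{intro_main}. Theorems \ref{intro_hyperelliptic} and \ref{intro_hypersurface} follow by Proposition \ref{defect_discriminant}. Indeed, $N>v(\Delta)$ ensures that the perturbed equation has non-zero discriminant, and for a curve $H^1(X_{\Kb},\Z/p^n)$ is dual to the $p^n$-torsion of the Jacobian.

\section{Ramification}\label{section_ramification}

Let $L/K$ be a totally ramified finite Galois extension with group $G$ and uniformiser $\pi_L$. For $g\in G$ put
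\[\nu(g)=v(g\pi_L-\pi_L),\qquad u(g)=\sum_{\tau\in G}\min\big(\nu(\tau),\nu(g)\big).\]
The image of $G_K^{(u)}$ in $G$ is $\{g:u(g)\ge u\}$; see \cite[Chapter IV, \S3]{Ser79} and \cite[\S1]{Fon85}. We join $g$ to the identity by a connected family of untilts that stay $u(g)$-close over $K$. Let
\[Z=\Spa\big(C^\flat\langle T^{1/p^\infty}\rangle,\ \OO_{C^\flat}\langle T^{1/p^\infty}\rangle\big)\]
be the perfectoid closed unit disc.

\begin{lemma}\label{path}
Let $g\ne1$, and suppose that $N=u(g)>1$. There are maps $z,z':Z\to\Spd L$ with the following properties:
\begin{enumerate}
\item at $T=0$, both are given by the untilt $C$ with the inclusion $L\subseteq C$;
\item at $T=1$, the map $z$ is given by the inclusion $L\subseteq C$, and $z'$ is given by $g^{-1}:L\to C$;
\item the induced maps $Z\to\Spd K$ are $N$-close.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k$ be the residue field of $K$, and choose $\varpi\in\OO_{C^\flat}$ with $\varpi^\sharp=\pi_L$. Put $A=W(\OO_{C^\flat}\langle T^{1/p^\infty}\rangle)$, $A_K=A\otimes_{W(k)}\OO_K$ and $A_L=A\otimes_{W(k)}\OO_L$. Let $\beta=g\pi_L-\pi_L$. Since $u(g)>1$, it is divisible by $\pi_L^2$. Define elements of $A_L$ by
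\[\theta=\pi_L-[\varpi],\qquad\theta'=\pi_L+[T]\beta-[\varpi],\]
and put $R=A_L/\theta$ and $R'=A_L/\theta'$.

Both $\theta$ and $\theta'$ have the form $(\text{unit})\cdot\pi_L-[\varpi]$. So $A\to R'$ is surjective modulo $[\varpi]$, and hence surjective by Nakayama's lemma. Its kernel is then the Fitting ideal of the $A$-module $R'$, which is generated by the norm of $\theta'$ to $A$. This norm is congruent to $(\text{unit})\cdot p$ modulo $[\varpi]$, so it is primitive of degree one. Thus $R'$ is an untilt of $Z$ \cite[\S6.2]{SW20}. It is an $\OO_L$-algebra in which $\pi_L$ is a unit multiple of $[\varpi]$. The same holds for $R$. This defines $z$ and $z'$.

At $T=0$ we have $\theta'=\theta$, and at $T=1$ we have $\theta'=g\pi_L-[\varpi]$. This gives (1) and (2).

For (3), take $t=\varpi^{[L:K]}$, so that $[t]$ generates $\pi R$ and $\pi R'$. Let $\Nm$ be the norm from $A_L$ to $A_K$. The argument with Fitting ideals also gives $R=A_K/\Nm\theta$ and $R'=A_K/\Nm\theta'$. The image of $\Nm\theta'$ in $R$ and the image of $\Nm\theta$ in $R'$ are respectively
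\[\prod_{\tau\in G}\big(\tau\pi_L-\pi_L+[T]\,\tau\beta\big)\qquad\text{and}\qquad\prod_{\tau\in G}\big(\tau\pi_L-\pi_L-[T]\,\beta\big).\]
In each product, the factor indexed by $\tau$ is divisible by an element of $\OO_L$ of valuation $\min(\nu(\tau),\nu(g))$. So both products are divisible by $[t^N]$. Therefore
\[(\Nm\theta,[t^N])=(\Nm\theta',[t^N])\]
as ideals of $A_K$. This identifies $R/[t^N]$ with $R'/[t^N]$ as algebras over both $A$ and $\OO_K$, and the identification persists on every test space over $Z$.
\end{proof}

\begin{thm}\label{ramification}
Let $\X$ be a proper model of defect at most $h$. Then $G_K^{(u)}$ acts trivially on $H^i(X_{\Kb},\Z/p^n)$ for $u>2h+e\,b(n,i)$. For a prime $\ell\ne p$, it acts trivially on $H^i(X_{\Kb},\Z/\ell^n)$ for $u>\max(1,2h)$.
\end{thm}
\begin{proof}
Let $H=H^i(X_{\Kb},\Lambda)$ be the module in question, and let $L/K$ be the extension that it cuts out. After an unramified base change we may assume that $L/K$ is totally ramified. Suppose that some $g\ne1$ in $\Gal(L/K)$ has $N=u(g)$ larger than the stated bound. Then $N>1$. We will show that $g$ acts trivially on $H$, which is a contradiction.

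Let $\mathcal H$ be the v-sheaf on $\Spd K$ associated with $S\mapsto H^i(X_S,\Lambda)$. Over $\Spd C$, the natural map from the constant sheaf $H$ to $\mathcal H$ is an isomorphism. Indeed, by \cite[Proposition 14.9]{Sch17} this can be checked on geometric points. There it follows from \cite[Theorem 3.7.2]{Hub96} and the invariance of the cohomology of a proper variety under extension of algebraically closed fields. So $\mathcal H$ is the locally constant sheaf attached to the Galois module $H$, and it is constant over $\Spd L$.

Take $z,z'$ from Lemma \ref{path}, and apply Theorem \ref{comparison} with $\X'=\X$ and the identity congruence. We obtain a map of sheaves $\Phi:z^*\mathcal H\to z'^*\mathcal H$ on $Z$. The two maps to $\Spd L$ identify both sheaves with the constant sheaf $H$. Since $Z$ is connected, $\Phi$ is given by a single endomorphism $\Psi$ of $H$.

At $T=0$ and at $T=1$ the two maps to $\Spd K$ coincide. By the last assertion of Theorem \ref{comparison}, $\Phi$ is the identity of $H^i(X_C,\Lambda)$ at both points. At $T=0$ the two trivialisations agree, so $\Psi=1$. At $T=1$ they differ by $g^{-1}$, so $g^{-1}\Psi=1$. Hence $g$ acts trivially on $H$.
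\end{proof}

\begin{proof}[Proof of Corollary \ref{intro_global}]
The root discriminant of a Galois number field is $\prod_pp^{d_p}$, where $d_p$ is the valuation of the local different, normalised by $v(p)=1$. We have $d_p=\sum_{\tau\ne1}\nu(\tau)$, the sum being over the inertia group. At a ramified prime this is at most $\max_{g\ne1}u(g)$.

In (1), the primes not dividing $M\Delta$ are unramified by smooth proper base change. At the other primes we apply Theorem \ref{ramification} and Proposition \ref{defect_discriminant} to each primary part of the cohomology. This gives $d_p\le v(\Delta)$ if $p\nmid M$, since then $v(\Delta)\ge1$. It gives $d_p\le v(\Delta)+b(n,d)$ if $p^n\|M$ with $n\ge1$. Part (2) is the same, with $4\Delta$ in place of $\Delta$ and $d=1$.
\end{proof}

\section{Optimality}\label{section_optimality}

We prove Theorem \ref{intro_optimal}. Both families of examples use the following lemma.

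\begin{lemma}\label{indivisible}
Let $\mathcal E$ be a one-dimensional formal group of height one over $\OO_K$ whose $p$-torsion is $K$-rational, and let $r\ge1$. Then there is a $K$-point $\beta$ of $\mathcal E$ with $v(\beta)\ge e(r+\frac1{p-1})$ which is $p^r$ times a point not defined over $K$.
\end{lemma}
\begin{proof}
Let $\mathcal E_c$ be the subgroup of points of valuation at least $c$, and take $c=e/(p-1)$. The Newton polygon of $[p]$ shows that $[p^r]:\mathcal E_c\to\mathcal E_{c+re}$ is surjective on $\Kb$-points, with kernel of order $p$. On $K$-points this map is $p$-to-one onto its image, and locally it multiplies Haar measure by $|p^r|_K$. So its image has index $p$ in $\mathcal E_{c+re}(K)$. Take $\beta$ outside this image.
\end{proof}

\subsection{Tate curves}
Fix a rational number $\sigma>0$. Choose $K$ containing $\mu_{p^n}$ and a $p^n$-th power $q$ with $v(q)=2\sigma e$. Lemma \ref{indivisible}, applied to $\widehat{\mathbb G}_m$, gives a unit $x\equiv1\bmod\pi^{e\,b(n,1)}$ which is not a $p^n$-th power in $K$. The Galois action is trivial on $E_q[p^n]$ and non-trivial on $E_{qx}[p^n]$.

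The coefficients of the Tate curve $E_q$ lie in $\Z[[q]]$. So the Weierstrass models of $E_q$ and $E_{qx}$ are $N$-close with $N=v(q)+e\,b(n,1)$. By Proposition \ref{defect_discriminant} we have $2h\le v(q)$, and Theorem \ref{main_result} rules out strict inequality. This proves Theorem \ref{intro_optimal}(1).

For $q=\pi$ and arbitrary $K$ we have $2h\le1$. The field $K(E_q[p^n])=K(\mu_{p^n},\pi^{1/p^n})$ has greatest upper break $1+e(n+\frac1{p-1})$ in Fontaine's numbering; see for example \cite{Hat09}. So the bound of Theorem \ref{ramification} is attained.

\subsection{Smooth models}
Let $i=p^s$, $r=n+s$ and $\Lambda=\Z/p^n$, so that $b(n,i)=r+\frac1{p-1}$. We first find open varieties whose cohomology in degree $i$ detects divisibility by $p^r$. We then pass to smooth projective ones. All cohomology in this subsection is taken over $\Kb$, and we enlarge $K$ finitely many times.

Let $E$ be an elliptic curve over $\OO_K$ with ordinary reduction, and let $P\in E(K)$ have non-zero reduction. For $Q\in E\setminus\{0\}$, let $D_Q\subseteq E^i$ be the union of the $i+1$ divisors
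\[x_1=0,\quad x_1=x_2,\quad\dots,\quad x_{i-1}=x_i,\quad x_i=Q,\]
and let $U_Q$ be its complement. As $Q$ varies, $D_Q$ is a relative simple normal crossings divisor. So the groups $H^i(U_Q,\Lambda)$ form a local system on $E_K\setminus\{0\}$.

\begin{lemma}\label{open_example}
Suppose that $E[p^r]\subseteq E(K)$, that $P\in p^rE(K)$, and that $G_K$ acts trivially on $H^i(U_P,\Lambda)$. For $Q\in E(K)\setminus\{0\}$, the action on $H^i(U_Q,\Lambda)$ is trivial if and only if $Q\in p^rE(K)$.
\end{lemma}
\begin{proof}
We compute the geometric monodromy over $\mathbb C$. Beilinson's theorem \cite[Proposition 3.4]{DG05}, in the integral form of \cite[Theorem 1.1]{Loo24}, describes the homology of the pair $(E^i,D_Q)$. It vanishes below degree $i$. In degree $i$ it is naturally the free abelian group on the homotopy classes of paths from $0$ to $Q$, modulo the $(i+1)$-st power of the augmentation ideal.

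By duality, $H^i(U_Q,\Lambda)$ is therefore isomorphic to $\Lambda[x,y]/(x,y)^{i+1}$. The monodromy factors through $\pi_1(E)=\Z^2$, whose generators act as multiplication by $1+x$ and $1+y$. For $1\le k\le p^j$, the $p$-adic valuation of $\binom{p^j}k$ is $j$ minus that of $k$. So each generator has order $p^{n+s}$, and the kernel of the action is $p^r\Z^2$.

Thus the local system and the $E[p^r]$-torsor $[p^r]:E\to E$ define homomorphisms on $\pi_1(E_K\setminus\{0\})$ that have the same kernel on the geometric fundamental group. Both are trivial on the section given by $P$, so they have the same kernel. Restricting to the section given by $Q$ proves the lemma.
\end{proof}

Let $\mathcal S$ be the spectrum of the completed local ring of $E$ at the reduction of $P$. The next construction follows the method of Godeaux, Serre and Raynaud \cite{Ser58,Ray79}.

\begin{lemma}\label{projective_example}
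After a finite extension of $K$, there is a smooth projective morphism $\Y\to\mathcal S$ with the following property. For every point $Q$ of $\mathcal S$ over a finite extension of $K$, the fibre $Y_Q$ is geometrically connected, and the Galois module $H^i(U_Q,\Lambda)$ is a subquotient of $H^i(Y_Q,\Lambda)$.
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the stack obtained from $E^i\times\mathcal S$ by taking a $p^M$-th root of each component of the divisor. It is a smooth proper tame stack over $\mathcal S$. At a point of characteristic zero lying on $c$ components, the pushforward of $\Lambda$ from $\mathcal R_Q$ to $E^i$ has stalk $\RG(\mu_{p^M}^c,\Lambda)$. The colimit of these over $M$ is $\RG(\Z_p(1)^c,\Lambda)$, which is the stalk of the pushforward from $U_Q$. Hence
\[H^i(\mathcal R_Q,\Lambda)\longrightarrow H^i(U_Q,\Lambda)\]
is surjective for large $M$. The topological type of $(E^i,D_Q)$ does not depend on $Q$, so we can fix one $M$ that works for all $Q$.

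Let $L_0,\dots,L_i$ be the tautological roots on $\mathcal R$ of the line bundles of the components. Consider the projective bundle
\[\mathcal P=\mathbb P\big((\OO\oplus L_0\oplus\dots\oplus L_i)^{\oplus(2i+2)}\big)\longrightarrow\mathcal R,\]
and let $m$ be the relative dimension of $\mathcal P$ over $\mathcal S$. Let $\mathcal P^\circ$ be the open locus where each of the $i+2$ blocks of coordinates is non-zero. Stabilisers are trivial on $\mathcal P^\circ$, and its complement has codimension $2i+2$ in every fibre. The coarse space of $\mathcal P$ is the relative Proj over $E^i\times\mathcal S$ of the invariants in the symmetric algebra, so it is projective over $\mathcal S$. It contains $\mathcal P^\circ$ as a smooth open subscheme.

After extending the residue field, Bertini's theorem gives $m-2i-1$ hyperplane sections of the closed fibre of the coarse space whose intersection lies in $\mathcal P^\circ$ and is transverse. Lifting their equations gives a smooth projective $\mathcal S$-scheme $\Y\subseteq\mathcal P^\circ$.

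Let $Y_Q^\circ$ be the preimage of $U_Q$ in $Y_Q$. Each fibre of $Y_Q^\circ\to U_Q$ is cut out in $\mathbb P^{m-i}$ by $m-2i-1$ equations. Its complement is covered by that many affine opens, so has no compactly supported cohomology in degrees at most $i+1$. By proper base change, $Y_Q^\circ$ has the same cohomology in degrees at most $i$ as the projective bundle over $U_Q$. In particular $Y_Q^\circ$ is connected. It is dense in $Y_Q$ if the hyperplanes are general, so $Y_Q$ is connected too.

It also follows that $H^i(U_Q,\Lambda)\to H^i(Y_Q^\circ,\Lambda)$ is injective. Its image lies in the image of $H^i(Y_Q,\Lambda)$, because every class extends to $\mathcal R_Q$ and $Y_Q$ maps to $\mathcal R_Q$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_optimal}(2)]
Enlarge $K$ so that $E[p^r]\subseteq E(K)$, $P\in p^rE(K)$, and $G_K$ acts trivially on $H^i(Y_P,\Lambda)$. Take $\beta$ as in Lemma \ref{indivisible} for the formal group of $E$. Since $E[p^r]$ is rational, $\beta\notin p^rE(K)$.

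Put $Q=P+\beta$. The points $P,Q\in\mathcal S(\OO_K)$ agree modulo $\pi^N$ with $N=e\,b(n,i)$, so the smooth models $\Y_P$ and $\Y_Q$ are $N$-close. By Lemmas \ref{open_example} and \ref{projective_example}, $G_K$ acts non-trivially on $H^i(Y_Q,\Lambda)$. The two Galois modules are therefore not isomorphic.
\end{proof}

\begin{remark}
If $p^s\le i<p^{s+1}$, then $b(n,i)<b(n,p^s)+1$. So for every $i$, the constant $b(n,i)$ in Theorem \ref{intro_main} exceeds the best possible constant by less than $1$.
\end{remark}

\begin{thebibliography}{BMS19}

\bibitem[AS02]{AS02} A. Abbes and T. Saito, Ramification of local fields with imperfect residue fields, \emph{Amer. J. Math.} 124 (2002).

\bibitem[Abr90]{Abr90} V. Abrashkin, Ramification in \'etale cohomology, \emph{Invent. Math.} 101 (1990).

\bibitem[Abr15]{Abr15} V. Abrashkin, Ramification estimate for Fontaine--Laffaille Galois modules, \emph{J. Algebra} 427 (2015).

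\bibitem[Ber94]{Ber94} V. Berkovich, Vanishing cycles for formal schemes, \emph{Invent. Math.} 115 (1994).

\bibitem[BL22a]{BLa} B. Bhatt and J. Lurie, Absolute prismatic cohomology, arXiv:2201.06120.

\bibitem[BL22b]{BLb} B. Bhatt and J. Lurie, The prismatization of $p$-adic formal schemes, arXiv:2201.06124.

\bibitem[BMS19]{BMS19} B. Bhatt, M. Morrow and P. Scholze, Topological Hochschild homology and integral $p$-adic Hodge theory, \emph{Publ. Math. IH\'ES} 129 (2019).

\bibitem[BS22]{BS22} B. Bhatt and P. Scholze, Prisms and prismatic cohomology, \emph{Ann. of Math.} 196 (2022).

\bibitem[CL11]{CL11} X. Caruso and T. Liu, Some bounds for ramification of $p^n$-torsion semi-stable representations, \emph{J. Algebra} 325 (2011).

\bibitem[Cou21]{Cou21} P. \v{C}oupek, Crystalline condition for $A_{\mathrm{inf}}$-cohomology and ramification bounds, arXiv:2108.03833.

\bibitem[Cou24]{Cou24} P. \v{C}oupek, Ramification bounds via Wach modules and $q$-crystalline cohomology, arXiv:2410.23453.

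\bibitem[DG05]{DG05} P. Deligne and A. Goncharov, Groupes fondamentaux motiviques de Tate mixte, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 38 (2005).

\bibitem[Elk73]{Elk73} R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 6 (1973).

\bibitem[Fon85]{Fon85} J.-M. Fontaine, Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$, \emph{Invent. Math.} 81 (1985).

\bibitem[Fon93]{Fon93} J.-M. Fontaine, Sch\'emas propres et lisses sur $\Z$, in \emph{Proceedings of the Indo-French Conference on Geometry (Bombay, 1989)}, Hindustan Book Agency, 1993.

\bibitem[HLS24]{HLS} J. Hahn, I. Levy and A. Senger, Crystallinity for syntomic cohomology, \'etale cohomology, and algebraic $K$-theory, arXiv:2409.20543.

\bibitem[Hat09]{Hat09} S. Hattori, On a ramification bound of torsion semi-stable representations over a local field, \emph{J. Number Theory} 129 (2009).

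\bibitem[Hub93]{Hub93} R. Huber, Continuous valuations, \emph{Math. Z.} 212 (1993).

\bibitem[Hub96]{Hub96} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Kis99]{Kis99} M. Kisin, Local constancy in $p$-adic families of Galois representations, \emph{Math. Z.} 230 (1999).

\bibitem[Loo24]{Loo24} E. Looijenga, On the motivic description of truncated fundamental group rings, arXiv:2403.03748.

\bibitem[Ray79]{Ray79} M. Raynaud, ``$p$-torsion'' du sch\'ema de Picard, \emph{Ast\'erisque} 64 (1979).

\bibitem[Sch17]{Sch17} P. Scholze, \'Etale cohomology of diamonds, arXiv:1709.07343.

\bibitem[SW20]{SW20} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, 2020.

\bibitem[Schr25]{Schr} J. Schrettner, Local constancy of reduction type and related invariants for curves in $p$-adic families, arXiv preprint, 2025.

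\bibitem[Ser58]{Ser58} J.-P. Serre, Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$, in \emph{Symposium internacional de topolog\'ia algebraica}, Mexico City, 1958.

\bibitem[Ser79]{Ser79} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\end{thebibliography}
\end{document}
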